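# Entire free boundary graphs for the one-phase problem in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 8$ we construct a global minimizer of the Alt–Caffarelli functional in $\mathbb R^n$ whose free boundary is the graph of a non-affine entire analytic function. More generally, every strictly stable, strictly minimizing cone in $\mathbb R^d$ with an isolated singularity is the blow-down of such a solution in $\mathbb R^{d+1}$. No symmetry or spectral gap is assumed, and we determine the leading asymptotics of the graph.

## 1. Introduction

Nonnegative minimizers of $J(u;D)=\int_D|\nabla u|^2+|\{u>0\}\cap D|$ solve

$$\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }F(u)=\partial\{u>0\}.\tag{1}$$

A *global minimizer* is one that minimizes $J$ in every ball. De Silva [D] asked whether (1) has an entire solution whose free boundary is a non-planar graph, in analogy with the minimal graph of Bombieri, De Giorgi and Giusti [BDG]. She predicted that one exists for $n\ge8$.

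**Previous results.**

- The global theorem of [D, Theorem 1.2] is conditional. It gives a continuous non-planar graph, assuming that a suitable ordered pair of monotone global barriers exists.
- De Silva and Jerison [DJ2] proved that minimizing free boundary graphs are smooth.
- Engelstein, Fernández-Real and Yu [EFY] proved that entire graphical solutions are flat for $n\le n^*+1$, where $n^*$ is the largest dimension in which all minimizing cones are flat. They noted that no analogue of [BDG] had been found.
- One has $4\le n^*\le6$ by [CJK, JS, DJ1], and $n^*=6$ by the recent preprint [O]. Thus entire graphs are flat for $n\le7$.

To my knowledge, no non-flat entire graph solving (1) was known in any dimension. Kamburov's example in $\mathbb R^9$ [Ka] concerns a different problem, with two free boundaries.

**Theorem A.** *For every $n\ge8$ there is a global minimizer $u$ in $\mathbb R^n$ with $\{u>0\}=\{x_n>f(x')\}$, where $f:\mathbb R^{n-1}\to\mathbb R$ is analytic and not affine. It solves (1) classically, and $\partial_nu>0$ on $\overline{\{u>0\}}$.*

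By [EFY] and [O], this range of dimensions is optimal. Theorem A follows from a general result, which needs some notation.

### Cones and leaves

A *regular minimizing cone* is a non-flat, nonzero, 1-homogeneous global minimizer $U$ in $\mathbb R^d$ with $F(U)\setminus\{0\}$ smooth. Put $r=|x|$, $\omega=x/r$, $\Omega=\{U>0\}$ and $\Sigma=\Omega\cap S^{d-1}$. The set $\Sigma$ is connected [CJK]. On $\partial\Omega\setminus\{0\}$ let $\nu=\nabla U$ and $H=-U_{\nu\nu}>0$. A *Jacobi field* on $\Omega$, or on $\Omega\times\mathbb R$, is a classical solution away from $r=0$ of

$$\Delta h=0\ \text{ in the interior},\qquad h_\nu+Hh=0\ \text{ on the boundary}.$$

Let $\phi_j$ be orthonormal eigenfunctions of $-\Delta_\Sigma$ with this boundary condition, with eigenvalues $\Lambda_1<\Lambda_2\le\cdots$. Then $\Lambda_1<0$, and we take $\phi_1>0$ on $\overline\Sigma$. The cone is *strictly stable* if $\Lambda_1>-(d-2)^2/4$. In that case let $\mu_j$ be the larger root of $\mu(\mu+d-2)=\Lambda_j$, and set

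$$\gamma=-\mu_1>0,\quad \gamma_+=d-2-\gamma,\quad m=d-2\gamma>2,\quad \theta=\frac1{1+\gamma},\quad \Phi=r^{-\gamma}\phi_1 .$$

De Silva, Jerison and Shahgholian [DJS, Theorem 1.1] proved the following. There are global minimizers $U_{-1}\le U\le U_1$ with analytic free boundaries, with $U_1(0)>0$ and $U_{-1}=0$ near $0$, such that the graphs of

$$U_0=U,\qquad U_t(x)=|t|^\theta\, U_{\operatorname{sgn}t}(x/|t|^\theta)\quad(t\neq0)$$

foliate the upper half-space. In particular $U_s<U_t$ on $\overline{\{U_s>0\}}$ for $s<t$. For each sign there are $c,\alpha>0$ and $q\in\{\gamma,\gamma_+\}$ such that

$$U_{\pm1}=U\pm c\,r^{-q}\phi_1+O(r^{-q-\alpha})$$

at infinity in the common positivity set, and the free boundary has the corresponding expansion.

Following Hardt and Simon [HS], we call $U$ *strictly minimizing* if $q=\gamma$ for both signs. We then dilate $U_{\pm1}$ so that $c=1$. Define $T(x)$ by $x\in F(U_{T(x)})$. The function $T$ is homogeneous of degree $1+\gamma$, negative in $\Omega$ and positive outside $\overline\Omega$. Moreover $U_t(x)>0$ if and only if $t>T(x)$.

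Write $X=(x,y)\in\mathbb R^d\times\mathbb R$ and $\rho=\max(r,|y|)$.

**Theorem B.** *Let $U$ be a strictly stable, strictly minimizing regular cone in $\mathbb R^d$. There is a global minimizer $u$ in $\mathbb R^{d+1}$ such that:*

1. *$\{u>0\}=\{y>f(x)\}$ with $f$ analytic on $\mathbb R^d$, and $\partial_yu>0$ on $\overline{\{u>0\}}$.*
2. *For every $\eta>0$, we have $U_{y-\eta\rho}(x)\le u(x,y)\le U_{y+\eta\rho}(x)$ when $\rho$ is large. In particular $u(RX)/R\to U(x)$ as $R\to\infty$.*
3. *$f(x)=T(x)+o(|x|+|T(x)|)$ as $|x|\to\infty$.*

**Method.** We solve Dirichlet problems in large cylinders with data close to $U+y\Phi$. The Jacobi fields $r^{\mu_j}\phi_j$ with $\mu_j<1-\gamma$ could dominate $y\Phi$ at small scales, and we remove them by a degree argument. No global barriers in $\mathbb R^{d+1}$ are needed.

Prescribing a tangent cylinder follows Simon's work on minimal graphs [S]. The separate treatment of low modes goes back to [CHS]. Leaves are used to control solutions near a singular axis in [ES], and the sliding method is from [BN].

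## 2. Preliminaries

Until Section 8, $U$ is as in Theorem B. Functions of $x$ are also regarded as functions of $X$. *Monotone* means nondecreasing in $y$, and $Q_R=\{\rho<R\}$.

Extend $U|_{\overline\Sigma}$ smoothly to the sphere so that it is negative outside $\overline\Sigma$. Let $\tilde U$ be the 1-homogeneous extension of this function. Extend each $\phi_j$ smoothly to the sphere, keeping $\phi_1>0$. We write

$$[q]=(\tilde U+q)^+ .$$

Fix a small $\sigma\in(0,\min(1,m-2))$ and put $p=\gamma+\sigma<\gamma_+$. In $\Omega$,

$$\Delta(r^{-p}\phi_1)=-\sigma(m-2-\sigma)r^{-p-2}\phi_1 .$$

Hence for small $c_0>0$ the function $\psi=\phi_1-c_0\tilde U$ is positive on the sphere, and $\Psi=r^{-p}\psi(\omega)$ satisfies

$$\Delta\Psi\le-cr^{-p-2}\ \text{ on }\overline\Omega\setminus\{0\},\qquad \Psi_\nu+H\Psi\le-cr^{-p-1}\ \text{ on }\partial\Omega\setminus\{0\}.\tag{2}$$

If $\sigma$ is small enough, the expansion of the leaves gives

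$$[t\Phi-C|t|^{1+\sigma\theta}\Psi]\le U_t\le[t\Phi+C|t|^{1+\sigma\theta}\Psi]\qquad\text{for }r\ge K_0|t|^\theta .\tag{3}$$

In the thin strip between the two free boundaries this follows from Taylor's formula, as in [DJS, §3].

Let $N\ge1$ be the number of indices with $\mu_j<1-\gamma$. Fix $\kappa$ so small that

$$0<\kappa<\sigma\gamma\theta,\qquad \mu_N<\beta:=1-\gamma-\kappa .\tag{4}$$

Note that $0<\beta+p<2$. Our weight is

$$W_S=\max(\rho,S)^{\beta+p}\,r^{-p}.$$

We use the following standard facts [AC, KN, V].

**(M1)** Minimizers are subharmonic viscosity solutions of (1). A sequence of minimizers bounded in $L^1_{\rm loc}$ subconverges locally uniformly to a minimizer. A function independent of $y$ is a global minimizer in $\mathbb R^{d+1}$ if and only if it is one in $\mathbb R^d$. For Lipschitz data on a bounded convex domain, minimizers exist and satisfy uniform Hölder estimates up to the boundary [Gi, Chapter 7].

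**(M2)** If $\sup_{B_s(X)}u\le c_ns$, then $u=0$ in $B_{s/2}(X)$. The proof uses only competitors below $u$. So it also applies to the extension by zero across a part of the fixed boundary where the data vanish.

**(M3)** If minimizers $v_k$ converge locally uniformly to $U$ away from $\{r=0\}$, then their free boundaries converge smoothly there. Locally $v_k=\tilde v_k^{\,+}$, where $\tilde v_k\to\tilde U$ smoothly.

If $v$ is a minimizer and $\tilde U+q$ has bounded Lipschitz constant, then

$$|v-[q]|\le\delta\ \text{ in }B_{C\delta}(X)\quad\Longrightarrow\quad[q-\delta]\le v\le[q+C'\delta]\ \text{ at }X.\tag{5}$$

Indeed, if $v(X)>0$, then (M2) gives a point within distance $C\delta$ where $v>\delta$. At that point $\tilde U+q>0$, so $(\tilde U+q)(X)\ge-C''\delta$. The lower bound is immediate.

**Lemma 1.** *The following hold, as do the statements with the inequalities reversed.*

*(a) Let $u$ minimize in a bounded Lipschitz domain $D$, and let $v$ be a global minimizer. If $u\le v$ on $\partial D$, then $u\le v$ in $D$.*

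*(b) Suppose minimizers $v_k$ converge locally uniformly on $\mathbb R^{d+1}$ to $v\le U_s$, and $s<t$. Then on each compact set $v_k\le U_t$ for large $k$.*

*(c) Let $v$ be a monotone global minimizer whose slices $v(\cdot,y)$ are bounded in $L^1_{\rm loc}(\mathbb R^d)$. If $v\le U_t$ on $\{r=L\}$, then $v\le U_t$ on $\{r\le L\}$.*

*Proof.* (a) We have $J(\max(u,v))+J(\min(u,v))=J(u)+J(v)$. So the function $\bar v$, equal to $\max(u,v)$ in $D$ and to $v$ outside, is a global minimizer. The function $\bar v-v\ge0$ is superharmonic in $\{\bar v>0\}$ and vanishes outside $D$. Every component of $\{\bar v>0\}$ is unbounded, so $\bar v=v$. For the reverse statement, use $v-\min(u,v)$ in $\{v>0\}$.

(b) Within the compact set, $U_t-U_s\ge c>0$ on a neighborhood of $\overline{\{U_s>0\}}$. Outside this neighborhood, $v_k=0$ for large $k$ by (M2). The reverse statement needs only uniform convergence.

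(c) Apply (a) in $B_L$ to the limits of $v$ as $y\to\pm\infty$. These are minimizers by (M1). ∎

## 3. A barrier estimate

Suppose $q$ is a finite sum of terms $f(r,y)\varphi(\omega)$, with fixed smooth functions $\varphi$. Suppose also that $|f|+r|\nabla f|+r^2|\nabla^2f|\le\zeta r$ with $\zeta$ small, and put $P=\tilde U+q$. Near $\partial\Omega$ we have

$$\Delta\tilde U=O(\tilde U^2/r^3),\qquad|\nabla\tilde U|^2=1-2H\tilde U+O(\tilde U^2/r^2).$$

Taylor's formula therefore gives

$$\begin{aligned}\Delta P(X)&=\Delta q(X')+O(\zeta^2/r)&&\text{if }P(X)\ge0,\\ |\nabla P(X)|^2&=1+2(q_\nu+Hq)(X'')+O(\zeta^2)&&\text{if }P(X)=0.\end{aligned}\tag{6}$$

Here $X'$ and $X''$ are the nearest points of $\overline\Omega\times\mathbb R$ and of $\partial\Omega\times\mathbb R$, respectively, with the same $(r,y)$ as $X$.

**Lemma 2.** *For each $A\ge1$ there are $K>K_0$ and $C'$ with the following property. Let $\tau>0$ and $\lambda=\tau^\theta<1/K$. Let $D=B_1\times I$, where $I$ is a bounded interval. Let $u\in C(\overline D)$ be a minimizer with $U_{-\tau}\le u\le U_\tau$. Let $h=\sum_{j\le N}f_j(r,y)\phi_j$ be a Jacobi field with*

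$$|f_j|+r|\nabla f_j|+r^2|\nabla^2f_j|\le A\tau r^{-\gamma}\quad\text{on }\overline D\cap\{r>0\}.$$

*If $u\le[h+A\tau\lambda^\sigma\Psi]$ on $\partial D\cap\{r\ge K\lambda\}$, then*

$$u\le[h+C'\tau\lambda^\sigma\Psi]\quad\text{on }E:=\overline D\cap\{r\ge K\lambda\}.$$

*The analogous statement holds for lower bounds, with $-\Psi$ in place of $\Psi$.*

*Proof.* By (3), there is $C_1\ge A$, independent of $K$, such that

$$u\le U_\tau\le\big[h+\tfrac12C_1\tau r^{-\gamma}\min(\phi_1,\psi)\big]\quad\text{for }r\ge K_0\lambda.\tag{7}$$

For $0\le s\le C_1\tau$ set

$$P_s=\tilde U+h+C_1\tau(K\lambda)^\sigma\Psi+s\Phi .$$

On $E$, formula (6) applies with $\zeta=C(\lambda/r)^{1+\gamma}$, where $C$ is independent of $K$. By (2), the linear terms in $r\Delta P_s$ and in $|\nabla P_s|^2-1$ are at most $-c(\lambda/r)^{1+\gamma}(K\lambda/r)^\sigma$. The errors are smaller than this by a factor $CK^{-1-\gamma}$. So for large $K$,

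$$\Delta P_s<0\ \text{ on }\{P_s\ge0\},\qquad|\nabla P_s|<1\ \text{ on }\{P_s=0\}.$$

By (7) and the hypothesis, $u\le P_0^+$ on $\partial E$ and $u\le P_{C_1\tau}^+$ on $E$. Let $s$ be the least parameter with $u\le P_s^+$ on $E$, and suppose $s>0$. Then $u(X_0)=P_s(X_0)$ at some $X_0\in E\cap\overline{\{u>0\}}$. The strict inequalities above exclude interior points of $E$. So $X_0\in\partial E$, and $u\le P_0^+$ forces $u(X_0)=P_s(X_0)=0$.

If $r(X_0)=K\lambda$, then (7) gives $u=0$ near $X_0$, a contradiction.

Otherwise $X_0\in\partial D$. Since $P_0<0$ near $X_0$, the boundary values of $u$ vanish there. Extended by zero, $u$ is subharmonic near $X_0$ and is supported in $\overline D\cap\{P_s\ge0\}$. The vector $\nabla P_s(X_0)$ is close to $\nu$, which is orthogonal to both $x$ and $e_y$. So near $X_0$ the support lies in a wedge of opening less than $\pi$. Hence $u=o(|X-X_0|)$, and (M2) again gives $u=0$ near $X_0$.

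Thus $s=0$, and we take $C'=C_1K^\sigma$.

For lower bounds, slide the strict subsolutions $P_s=\tilde U+h-C_1\tau(K\lambda)^\sigma\Psi-s\Phi$. Contact on $\partial E$ is impossible, because there $u\ge P_0>P_s$. ∎

## 4. Linearization and a Liouville theorem

**Lemma 3.** *Let $\delta_k,\tau_k$ be positive and tend to $0$, with $\tau_k^2=o(\delta_k)$. Let $q_k=(b_k+c_ky)\Phi$ with $b_k,c_k=O(\tau_k)$. Let $v_k$ be minimizers on domains exhausting $\mathbb R^{d+1}$, with $v_k-[q_k]=O(\delta_k)$ locally uniformly in $\{r>0\}$.*

*Then a subsequence of $(v_k-[q_k])/\delta_k$ converges locally uniformly in $\Omega\times\mathbb R$ to a Jacobi field $h$. If $h=0$, it converges to zero locally uniformly in all of $\{r>0\}$.*

*Proof.* All statements below are local in $\{r>0\}$. By (M3) and the implicit function theorem, the equation

$$\tilde v_k(X-w_k\nabla U)=U+w_k(1-|\nabla U|^2)$$

defines functions $w_k$ on $\overline\Omega\times\mathbb R$ that tend to zero smoothly. Indeed, in the limit the $w$-derivative of the left side minus the right side is $-1$.

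The map $\Theta_k(X)=X-w_k\nabla U$ is close to the identity and takes $\overline\Omega\times\mathbb R$ onto $\overline{\{v_k>0\}}$. Taylor's formula gives

$$(v_k-\tilde U)\circ\Theta_k=w_k+O(w_k^2).\tag{8}$$

By (5), $v_k-\tilde U-q_k=O(\delta_k)$ on $\overline{\{v_k>0\}}$. Hence $w_k=O(\tau_k+\delta_k)$, and then $w_k-q_k=O(\delta_k)$.

Pulling (1) back by $\Theta_k$ gives

$$\Delta w_k=\mathcal Q_1(x,w_k,\nabla w_k,\nabla^2w_k),\qquad\partial_\nu w_k+Hw_k=\mathcal Q_2(x,w_k,\nabla w_k).$$

Here the $\mathcal Q_i$ are fixed smooth functions that vanish to second order in $w_k$ and its derivatives. Regard the right sides as linear terms with small coefficients. Schauder estimates for the oblique problem then give $\|w_k\|_{C^{2,\alpha}}=O(\tau_k+\delta_k)$. Therefore

$$\|\mathcal Q_1\|_{C^{\alpha}}+\|\mathcal Q_2\|_{C^{1,\alpha}}=o(\delta_k).$$

Since $q_k$ is a Jacobi field, $(w_k-q_k)/\delta_k$ subconverges in $C^2$, up to the boundary, to a Jacobi field $h$. By (8),

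$$v_k-\tilde U-q_k=\delta_k\big(h\circ\Theta_k^{-1}+o(1)\big)\quad\text{on }\overline{\{v_k>0\}}.$$

This proves the first claim. It also proves the second, except at points where $v_k=0<\tilde U+q_k$. Such a point is close to $\partial\Omega\times\mathbb R$. Moving from it to $F(v_k)$ in the direction $\nu$ increases $\tilde U+q_k$. So if $h=0$, then $\tilde U+q_k=o(\delta_k)$ at that point too. ∎

**Lemma 4.** *Let $h$ be a Jacobi field on $\Omega\times\mathbb R$ with $|h|\le C(1+\rho)^{\beta+p}r^{-p}$. Then $h=\sum_{j\le N}c_jr^{\mu_j}\phi_j$ for some constants $c_j$.*

*Proof.* Fix $j$. Put $m_j=d+2\mu_j$ and $g=r^{-\mu_j}\int_\Sigma h\phi_j\,d\omega$. Then

$$g_{rr}+\frac{m_j-1}{r}g_r+g_{yy}=0,\qquad|g|+r|g_r|\le C(1+\rho)^{\beta+p}r^{-p-\mu_j},$$

where the bound on $g_r$ comes from interior estimates. Note that $p+\mu_j<m_j-2$, because $\sigma<m-2$.

Let $\hat g(r,\xi)$ be the Fourier transform in $y$, a tempered distribution in $\xi$. For $\xi\ne0$, the Bessel equation $Z''+\frac{m_j-1}rZ'=\xi^2Z$ has independent solutions $Z^0$ and $Z^\infty$, both smooth in $\xi$. The first is smooth at $r=0$, and the second decays exponentially as $r\to\infty$.

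For each of them, the Wronskian $r^{m_j-1}(Z\hat g_r-Z_r\hat g)$ is a distribution on $\{\xi\ne0\}$ independent of $r$. It vanishes for $Z^0$, as we see by letting $r\to0$. It vanishes for $Z^\infty$, as we see by letting $r\to\infty$. Thus $\hat g$ is supported at $\xi=0$.

Since $\beta+p<2$, it follows that $g=g_0(r)+yg_1(r)$. Each $g_i$ is a combination of $1$ and $r^{2-m_j}$, so it is constant by the bound at $r=0$. Along $|y|=r\to\infty$ we have $|g|\le Cr^{\beta-\mu_j}$. As $\beta-\mu_j<1$, we get $g_1=0$. For $j>N$ we have $\beta-\mu_j<0$, so also $g_0=0$. ∎

## 5. A continuous family of monotone minimizers

For $j\le N$, let $e_j(r)=r^{\mu_j}(1+O(r^2))$ be the power series solution of

$$e''+\frac{d-1}re'-\frac{\Lambda_j}{r^2}e=\frac{\pi^2}4e.$$

Its coefficients are positive, so $e_j\ge r^{\mu_j}$. For $a\in\mathbb R^N$ define the Jacobi fields

$$h_a=\cos(\pi y/2)\sum_{j\le N}a_je_j(r)\phi_j,\qquad h_a^R(X)=R^\beta h_a(X/R).$$

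Fix $A_0=2|\Sigma|^{1/2}$.

**Proposition 5.** *For large $R$ there are monotone minimizers $u_{a,R}$ in $Q_R$, for $|a|\le A_0$, that depend continuously on $a$ in $C(\overline{Q_R})$ and satisfy*

$$\sup_{|a|\le A_0}\ \sup_{\overline{Q_R}\cap\{r>0\}}\frac{|u_{a,R}-[y\Phi+h_a^R]|}{W_R}\longrightarrow0\qquad\text{as }R\to\infty.\tag{9}$$

*Proof.* We work in $Q_1$. Put

$$\tau=R^{-\gamma},\qquad\lambda=\tau^\theta,\qquad\delta=R^{-\gamma-\kappa},\qquad h=\tau y\Phi+\delta h_a .$$

By (4), $\tau\lambda^\sigma=o(\delta)$ and $\delta=o(\tau)$. Prescribe the data $g_a=U_{\pm\tau}$ on $\{y=\pm1\}$ and

$$g_a=\min\Big\{U_\tau,\ \max\big\{U_{-\tau},\,[h+C_2\tau\lambda^\sigma y\Phi]\big\}\Big\}\quad\text{on }\{r=1\}.$$

If $C_2$ is large, (3) shows that the two definitions agree on the edges. The data are Lipschitz, uniformly in $a$, and continuous in $a$. They are monotone on the side, because $\partial_yh>0$ there. By Lemma 1(a), every minimizer with these data lies between $U_{-\tau}$ and $U_\tau$.

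*Uniqueness and monotonicity.* Let $u,v$ be minimizers with data $g_a$, and let $0<s<2$. Put $v^s(x,y)=v(x,y+s)$ and $D_s=B_1\times(-1,1-s)$. Then $u\le v^s$ on $\partial D_s$. As in Lemma 1(a), the function $\underline u$ equal to $\min(u,v^s)$ in $D_s$ and to $u$ elsewhere is a minimizer in $Q_1$. So $u-\underline u\ge0$ is superharmonic in $\{u>0\}$, and it vanishes for $y>1-s$.

Every component of $\{u>0\}$ meets the slab $\{y>1-s\}$. Indeed, by the maximum principle its closure contains a boundary point where $g_a>0$. Each such point is joined to the top face within $\{g_a>0\}$. On the side this follows from monotonicity. On the bottom, each component of $\{U_{-\tau}>0\}\cap\overline{B_1}$ reaches the side. Continuity of $u$ up to the boundary now gives the claim.

The strong maximum principle yields $u=\underline u$, that is, $u\le v^s$. Letting $s\to0$ and exchanging $u$ and $v$ shows that the minimizer $u_a$ is unique. Taking $v=u$ shows that it is monotone.

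*Continuity.* Let $a_k\to a$. A subsequence of $u_k=u_{a_k}$ converges uniformly, and weakly in $H^1$, to some $u$ with data $g_a$. Let $v$ be a competitor for $u$. Let $0\le\chi\le1$ be a cutoff equal to $1$ near $\partial Q_1$. Comparing $u_k$ with $(v+\chi(u_k-u))^+$ gives

$$J(u)+\int|\nabla(u_k-u)|^2-o(1)\le J(u_k)\le J(v)+|\{\chi>0\}|+\int|\nabla(u_k-u)|^2+o(1).$$

Shrinking the support of $\chi$ shows that $u$ is a minimizer. Hence $u=u_a$.

*The estimate.* By (3) and the monotonicity of $h$ on the side, the data lie between $[h\pm C\tau\lambda^\sigma\Psi]$ for $r\ge K_0\lambda$. Lemma 2 gives

$$|u_a-[h]|\le C\tau\lambda^\sigma r^{-p}=o(\delta)\,r^{-p}\qquad\text{for }r\ge K\lambda.$$

The same bound holds for $r<K\lambda$, since there

$$u_a+[h]\le C\lambda+C\tau r^{-\gamma}\le C\tau\lambda^\sigma r^{-p}.$$

Setting $u_{a,R}(X)=Ru_a(X/R)$ gives (9). ∎

## 6. The degree argument

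For $1\le S\le R$ and $j\le N$ define

$$\mathcal E_R(a,S)=\sup_{\overline{Q_R}\cap\{r>0\}}\frac{|u_{a,R}-[y\Phi]|}{W_S},\qquad G_R^j(a,S)=S^{-\beta}\int_\Sigma(u_{a,R}-U)(S\omega,0)\,\phi_j\,d\omega .$$

Since $p>\gamma$, the quotient extends continuously by zero to $r=0$. So $\mathcal E_R$ and $G_R=(G_R^1,\dots,G_R^N)$ are continuous in $(a,S)$. By (9) and bounded convergence,

$$G_R^j(a,sR)=s^{-\beta}e_j(s)\,a_j+o(1)\qquad\text{as }R\to\infty,\tag{10}$$

uniformly for $|a|\le A_0$ and $s$ in compact subsets of $(0,1]$.

**Proposition 6.** *There is $S_0$ such that, for $S_0\le S\le R$ and $|a|\le A_0$, the equalities $\mathcal E_R(a,S)=1$ and $G_R(a,S)=0$ cannot both hold.*

*Proof.* Suppose both hold for $(a_k,S_k,R_k)$ with $S_k\to\infty$. Write $u_k=u_{a_k,R_k}$. Choose $X_k=(x_k,y_k)$ with $r_k=|x_k|>0$ and

$$|u_k-[y\Phi]|(X_k)=W_{S_k}(X_k).\tag{11}$$

Put $\rho_k=\max(\rho(X_k),S_k)$, and define $\ell_k$ by $\ell_k^{1+p}=\rho_k^{\beta+p}$. By (4),

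$$\ell_k/\rho_k\to0,\qquad\rho_k\ell_k^{-1-\gamma}\to0.\tag{12}$$

After passing to a subsequence, one of the following cases occurs.

**Case 1: $\rho_k\ge cR_k$.** Let $a_k\to a$ and $S_k/R_k\to s$. If $s>0$, then (10) gives $a=0$.

If $s=0$, fix $t\in(0,1]$. The bound $\mathcal E_{R_k}\le1$ gives $|G_{R_k}(a_k,tR_k)|\le|\Sigma|^{1/2}$ for large $k$. By (10), $|a_j|e_j(t)\le Ct^\beta$. Since $\mu_j<\beta$, letting $t\to0$ again gives $a=0$.

Now $|h_{a_k}^{R_k}|\le C|a_k|W_{R_k}$, so (9) gives $|u_k-[y\Phi]|=o(W_{R_k})$ uniformly. But $W_{R_k}(X_k)\le CW_{S_k}(X_k)$. This contradicts (11).

In the remaining cases $\rho_k/R_k\to0$, so the rescaled domains below exhaust $\mathbb R^{d+1}$.

**Case 2: $r_k\le C\ell_k$.** Set $v_k(x,y)=u_k(\ell_kx,y_k+\ell_ky)/\ell_k$. By (12), on bounded sets,

$$|v_k-U|\le(1+o(1))r^{-p}+o(1)r^{-\gamma}.$$

As $p<d$, (M1) gives a locally uniform limit $v$. It is a monotone global minimizer with $|v-U|\le r^{-p}$. By (11), $|v_k-U|\ge c>0$ at the bounded points $(x_k/\ell_k,0)$. So $v\ne U$.

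On the other hand, (5) gives $[-Cr^{-p}]\le v\le[Cr^{-p}]$ for large $r$. Let $t>0$. Since $p>\gamma$, (3) implies $U_{-t}\le v\le U_t$ for large $r$. By Lemma 1(c), this holds everywhere. Letting $t\to0$ gives $v=U$, a contradiction.

**Case 3: $r_k/\ell_k\to\infty$.** There are two subcases.

- (i) If $r_k/\rho_k\to0$, put $L_k=r_k$ and $\bar y_k=y_k$.
- (ii) If $r_k\ge c\rho_k$, put $L_k=\rho_k$ and $\bar y_k=0$.

Set $v_k(x,y)=u_k(L_kx,\bar y_k+L_ky)/L_k$ and

$$q_k=L_k^{-1-\gamma}(\bar y_k+L_ky)\Phi,\qquad\tau_k=\rho_kL_k^{-1-\gamma},\qquad\delta_k=(\ell_k/L_k)^{1+p}.$$

By (12), $\tau_k\to0$, $\delta_k\to0$ and

$$\tau_k^2/\delta_k=(\rho_k\ell_k^{-1-\gamma})^2(\ell_k/L_k)^{1+\gamma-\sigma}\to0.$$

So Lemma 3 applies and yields a Jacobi field $h$. The rescaled points $X_k$ stay in a compact subset of $\{r>0\}$, so (11) shows that $h\ne0$.

In subcase (i) we have $|h|\le r^{-p}$. Lemma 4 then gives $h=0$, since all $\mu_j>-p$.

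In subcase (ii) we have $|h|\le\max(\rho,s)^{\beta+p}r^{-p}$, where $s=\lim S_k/\rho_k\in[0,1]$. Lemma 4 gives $h=\sum_{j\le N}c_jr^{\mu_j}\phi_j$. If $s>0$, the condition $G_{R_k}(a_k,S_k)=0$ passes to the limit by bounded convergence, so all $c_j=0$. If $s=0$, then $|h(x,0)|\le r^\beta$, and letting $r\to0$ shows that all $c_j=0$.

Both subcases contradict $h\ne0$. ∎

**Proposition 7.** *There is a monotone global minimizer $u$ in $\mathbb R^{d+1}$ with*

$$|u-[y\Phi]|\le W_{S_0}.\tag{13}$$

*Proof.* Fix a large $R$ and let

$$\mathcal O=\{(a,S):\ |a|\le A_0,\ S_0\le S\le R,\ \mathcal E_R(a,S)<1\}.$$

If $|a|=A_0$, then Bessel's inequality and (10) give

$$\mathcal E_R(a,S)\ge\mathcal E_R(a,R)\ge|\Sigma|^{-1/2}|G_R(a,R)|>1.$$

So $\mathcal O$ is relatively open in $\mathbb R^N\times[S_0,R]$, and $\mathcal E_R=1$ on its relative boundary. By Proposition 6, $G_R\ne0$ there. By homotopy invariance, the Brouwer degree $\deg(G_R(\cdot,S),\mathcal O_S,0)$ on the slice $\mathcal O_S$ is independent of $S$.

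By (10), $G_R(\cdot,R)$ has degree one on $\{|a|<A_0\}$, and its zeros satisfy $|a|=o(1)$. By (9), $\mathcal E_R(a,R)\le C|a|+o(1)$, so these zeros lie in $\mathcal O_R$. Hence the degree is one, and $\mathcal O_{S_0}$ is not empty.

Thus for each large $R$ some $u_{a,R}$ satisfies (13) in $Q_R$. These functions are bounded in $L^1_{\rm loc}$, and (M1) gives the required limit. ∎

## 7. Proof of Theorem B

Estimate (13) does not yet show that $F(u)$ meets every vertical line. For this we propagate it to the axis.

**Lemma 8.** *For each $\eta\in(0,1)$ there are $M,\tau_0>0$ with the following property. Let $0<\tau\le\tau_0L^{1+\gamma}$ and $|b|\le\tau$. Let $u$ be a monotone global minimizer such that, for $|y-y_0|\le ML$,*

$$U_{-\tau}\le u\le U_\tau\ \text{ when }r\le L,\qquad u\le U_b\ \text{ when }r=L.$$

*Then $u(\cdot,y_0)\le U_{b+\eta\tau}$ in $B_L$. If instead $u\ge U_b$ when $r=L$, then $u(\cdot,y_0)\ge U_{b-\eta\tau}$ in $B_L$.*

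*Proof.* We prove the upper bound; the lower bound is proved in the same way. Scale and translate so that $L=1$ and $y_0=0$. Put $\lambda=\tau^\theta$ and $M=4/\sqrt\eta$. The function

$$h=\Big(b+\frac{2\tau}{M^2}\Big(y^2+\frac{1-r^2}m\Big)\Big)\Phi$$

is a Jacobi field, because $\Delta(g\Phi)=(g_{rr}+\frac{m-1}rg_r+g_{yy})\Phi$ for $g=g(r,y)$. It satisfies $h\ge b\Phi$ on the side of $B_1\times(-M,M)$, and $h\ge\tau\Phi$ on the ends. By (3) and Lemma 2, there is $K'=K'(\eta)$ such that

$$u\le\big[(b+\tfrac14\eta\tau)\Phi+C\tau\lambda^\sigma\Psi\big]\le U_{b+\eta\tau/2}\qquad\text{for }K'\lambda\le r\le1,\ |y|\le1.$$

Suppose the conclusion fails in $B_{K'\lambda_k}$ for some $u_k$, $b_k$ and $\tau_k\to0$. We may assume $b_k/\tau_k\to b'$. The functions $v_k(X)=u_k(\lambda_kX)/\lambda_k$ subconverge to a monotone global minimizer $v$ with $U_{-1}\le v\le U_1$.

We have $v\le U_{b'+\eta/2}$ for $r\ge K'$, and hence everywhere by Lemma 1(c). By Lemma 1(b), $v_k(\cdot,0)\le U_{b'+3\eta/4}$ in $B_{K'}$ for large $k$. This is a contradiction. ∎

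Let $u$ be the minimizer from Proposition 7.

**Proof of statement 2.** Fix $\eta\le1/4$ and a point $(x_0,y_0)$ with $\rho_0=\rho(x_0,y_0)$ large. Put

$$L=\rho_0^{1-\kappa/(2\sigma)},\qquad I=[y_0-\eta\rho_0,\,y_0+\eta\rho_0].$$

By (4), $L/\rho_0^\theta\to\infty$. For $r\ge L/2$ and $\rho\le3\rho_0$, estimate (13) gives

$$|u-[y\Phi]|\le C\rho_0^{1-\kappa/2}r^{-\gamma}.$$

By (5) and (3), it follows that

$$U_{y_0-2\eta\rho_0}\le u\le U_{y_0+2\eta\rho_0}\qquad\text{for }L\le r\le\rho_0,\ y\in I.\tag{14}$$

By (13) and (M1), the functions $u(Lx,y_1+Ly)/L$ converge locally uniformly to $U$ as $\rho_0\to\infty$, uniformly for $y_1\in I$. So Lemma 1(b) gives

$$U_{-\tau}\le u\le U_\tau\ \text{ on }\overline{B_L}\times I,\qquad\text{with }\tau=\tau_0L^{1+\gamma}.$$

As long as $\tau\ge8\rho_0$, apply Lemma 8 with $b=\pm2\rho_0$; this is allowed by (14). Each application replaces $\tau$ by $\tau/2$ and shortens the interval by $ML$ at each end.

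After $O(\log\rho_0)$ steps the bounds hold with $\tau=8\rho_0$. The total length lost is $O(L\log\rho_0)=o(\rho_0)$. A final application, with $b=y_0\pm2\eta\rho_0$, gives

$$U_{y_0-10\eta\rho_0}\le u(\cdot,y_0)\le U_{y_0+10\eta\rho_0}\quad\text{in }B_L.$$

Together with (14), this covers the point $(x_0,y_0)$. Since $\eta$ is arbitrary, statement 2 follows.

**Proof of statement 1.** Let $x$ range over a fixed ball. By statement 2, $u(x,y)\ge U_{y/2}(x)>0$ for large positive $y$, and $u(x,y)\le U_{y/2}(x)=0$ for large negative $y$.

We now use [DJ2, Theorem 1.1]: if a minimizer in a cylinder is monotone and its free boundary stays a fixed distance from the top and bottom, then the free boundary is a smooth graph. Hence $\{u>0\}=\{y>f(x)\}$ with $f$ smooth on all of $\mathbb R^d$. By [KN], $f$ is analytic.

On $F(u)$ we have $\partial_yu=(1+|\nabla f|^2)^{-1/2}>0$. In $\{u>0\}$ we have $\partial_yu>0$ by the strong maximum principle.

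**Proof of statement 3.** Recall that $U_t(x)>0$ if and only if $t>T(x)$. Apply statement 2 at $y=f(x)$ and at heights slightly above it. For large $|x|$ this gives

$$|f(x)-T(x)|\le\eta\max(|x|,|f(x)|).$$

Since $\eta$ is arbitrary, statement 3 follows. This completes the proof of Theorem B. ∎

## 8. Proof of Theorem A

We show that the barriers normally used to prove minimality already imply strict minimality.

A continuous function $V\ge0$ is a *supersolution* if it is superharmonic in $\{V>0\}$, and $|\nabla\varphi(x_0)|\le1$ whenever $x_0\in F(V)$, $\varphi$ is smooth, $\varphi(x_0)=0$ and $\varphi\le V$ near $x_0$. It is a *subsolution* if it is subharmonic, and $|\nabla\varphi(x_0)|\ge1$ whenever instead $V\le\varphi^+$ near $x_0$.

Call $V$ *proper* if there is no component of $\{V>0\}$ on which it solves (1). Strict subsolutions and strict supersolutions are proper.

**Lemma 9.** *Let $U$ be a strictly stable regular minimizing cone. Suppose that on $\mathbb R^d$ there are:*

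- *a proper supersolution $V_+\ge U$ with $V_+(0)>0$;*
- *a proper subsolution $V_-\le U$, not identically zero, that vanishes near $0$.*

*Then $U$ is strictly minimizing.*

*Proof.* The construction of $\Psi$ in (2) used only strict stability. By (M3), for bounded $t$ the leaves $U_t$ have smooth extensions $\tilde U_t$ across their free boundaries near infinity, whose blow-downs converge smoothly to $\tilde U$ on annuli.

For large $r$, (2) and (6) therefore hold with $U_t$ in place of $U$. So, for $t$ in a bounded set, there is $L$ such that in $\{r\ge L\}$ and for all $0<\varepsilon\le1$,

$$(\tilde U_t-\varepsilon\Psi)^+\text{ is a strict subsolution},\qquad(\tilde U_t+\varepsilon\Psi)^+\text{ is a strict supersolution}.\tag{15}$$

Both the interior and the free boundary inequalities are strict.

Suppose $U_1$ has the fast rate $\gamma_+$. Let $t_0\ge0$ be the largest $t$ with $U_t\le V_+$. By properness and the strong maximum principle, $V_+>U_{t_0}$ in $\{U_{t_0}>0\}$. If $V_+$ vanished at a point of $F(U_{t_0})\setminus\{0\}$, Hopf's lemma would give $V_+\ge(1+c)U_{t_0}$ nearby. This is impossible for a supersolution. Hence $V_+>U_{t_0}$ on $\overline{\{U_{t_0}>0\}}$.

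For $t_0\le t\le t_0+1$ and large $r$,

$$\frac{\tilde U_t-V_+}{\Psi}\le\frac{U_t-U}{\Psi}\le Cr^{p-\gamma_+}.$$

Fix $L$ so that (15) holds and the right side is at most $1$ for $r\ge L$. Then choose $t\in(t_0,t_0+1]$ with $U_t\le V_+$ on $\overline{B_{2L}}$.

Suppose the supremum $\varepsilon$ of the left side over $\{r\ge L\}$ is positive. Since $p<\gamma_+$, it is attained at an interior point. There $\tilde U_t-\varepsilon\Psi$ touches $V_+$ from below, contrary to (15). So $U_t\le V_+$ everywhere, which contradicts the choice of $t_0$.

Suppose now that $U_{-1}$ has the fast rate. Let $t_0\le0$ be the least $t$ with $V_-\le U_t$. As before, $V_-<U_{t_0}$ on $\overline{\{V_->0\}}$. On this set,

$$(V_--\tilde U_t)/\Psi\le Cr^{p-\gamma_+}$$

for large $r$ and $t_0-1\le t\le t_0$. Choose $L$ as before, and then $t<t_0$ with $V_-\le U_t$ on $\overline{B_{2L}}$. A positive supremum $\varepsilon$ of this quotient would make $(\tilde U_t+\varepsilon\Psi)^+$ touch $V_-$ from above at a point of $\overline{\{V_->0\}}$, contrary to (15). So $V_-\le U_t$ everywhere, again a contradiction. ∎

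**Proof of Theorem A.** Let $U$ be the axially symmetric cone in $\mathbb R^7$. We use two known facts about it.

- It is a regular minimizing cone [DJ1]. De Silva and Jerison prove this by constructing a strict subsolution $V_-\le U$, nonzero and vanishing near $0$, and a strict supersolution $V_+\ge U$, positive at $0$, and sliding their dilations. Their verification is computer-assisted. See also [FR, §2.1] and the refinement in [FTW2].
- It is strictly stable [ERZ, Theorem 2.9; FTW1].

By Lemma 9, $U$ is strictly minimizing. Theorem B gives the required solution in $\mathbb R^8$. Its graph is not affine, because $R^{-1-\gamma}f(Rx)\to T(x)\not\equiv0$. For $n>8$, extend the solution as a constant in the remaining variables. ∎

**Remark.** Lemma 9 and Theorem B apply to every strictly stable regular cone whose minimality is established by such barriers. Non-congruent cones give non-congruent graphs, since their blow-downs differ. I do not claim Theorem B without its two strictness hypotheses.
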